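\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\it Remark}
\newtheorem{step}{\it Step}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\AAA}{\mathcal A}
\newcommand{\FFF}{\mathcal F}
\newcommand{\GGG}{\mathcal G}
\newcommand{\HHH}{\mathcal H}
\newcommand{\KKK}{\mathcal K}
\newcommand{\OOO}{\mathcal O}
\newcommand{\SSS}{\mathcal S}
\newcommand{\XXX}{\mathcal X}
\newcommand{\m}{\mathfrak m}
\newcommand{\Dcris}{D_{\mathrm{cris}}}
\DeclareMathOperator{\End}{End}
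\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Surfaces with maximal Picard number]{Finiteness of surfaces with
maximal Picard number\\ and their non-density in moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In any family of surfaces over $\Qb$, the members with $\rho=h^{1,1}$
that lie on no subfamily of Shimura type have only finitely many periods
(Theorem~1.1). It follows that surfaces with $\rho=h^{1,1}$ are not
Zariski dense among elliptic surfaces with $p_g\ge 2$, nor among surfaces
of degree $\ge 5$ in $\P^3$ (Theorem~1.2 and Corollary~1.3). The proofs use
the recently announced zero-free half-plane for Dedekind zeta functions.
\end{abstract}
\maketitle

\section{Introduction}
We call a smooth complex projective surface $X$ {\em maximal\/} if its
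Picard number $\rho(X)$ equals $h^{1,1}(X)$. Maximal $K3$ surfaces are
dense in moduli. They are classified by their oriented transcendental
lattices~\cite{SI}, and Shimada and Zhang~\cite{SZ} listed the data of their
elliptic fibrations with finite Mordell--Weil group. For $p_g\ge 2$ there
are the elliptic modular surfaces~\cite{Shioda} and a small stock of other
examples, surveyed by Beauville~\cite{Beauville}. In this paper we explain
this scarcity: within a family, infinitely many maximal Hodge structures
can only be produced by Shimura varieties.
\par\medskip
Let $\pi:\XXX\to S$ be a smooth projective family of polarized surfaces
$X_s$ with $p_g>0$. The base $S$ is smooth, irreducible and
quasi-projective, of any dimension, and everything is defined over
$\Qb\subset\C$. A point $s\in S(\C)$ is {\em maximal\/} if $X_s$ is. We put
$H:=R^2\pi_*\Z/\text{torsion}$. The {\em period\/} of $s$ is the
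isomorphism class of the polarized Hodge structure $H_s$.

For an irreducible closed subvariety $Z\subset S_\C$, let $M_Z$ be the
identity component of the Zariski closure of the monodromy group of $H$ on
the smooth locus of $Z$. The lifted period map of $Z$ takes values in one
orbit $D_Z$ of $M_Z(\R)^+$ in the period domain. We say that $Z$ is {\em of
Shimura type\/} if $\dim D_Z>0$ and this map has generic rank $\dim D_Z$.
In that case $D_Z$ is a Hermitian symmetric domain, and the periods of $Z$
fill up, generically, an arithmetic quotient of $D_Z$.

\begin{theorem}\label{thm:1}
The maximal points of $S$ that lie on no subvariety of Shimura type have
only finitely many periods. In particular, they give only finitely many
transcendental lattices.
\end{theorem}

\begin{theorem}\label{thm:2}
Suppose that the period map of $S$ is not constant.

{\rm (1)} If the maximal points are Zariski dense in $S$, then a very
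general point of $S$ lies on a subvariety $Z$ of Shimura type with $M_Z$
normal in $M_S$.

{\rm (2)} Suppose that $M_S$ is almost $\Q$-simple, or that the period map
has generic rank $1$. Then the maximal points are Zariski dense if and only
if $S$ is of Shimura type and contains a maximal point.
\end{theorem}

\begin{corollary}\label{cor:1}
The maximal surfaces lie in a proper Zariski closed subset of each of the
following\/{\rm :}
\begin{enumerate}
\item the space of Weierstrass equations of elliptic surfaces over $\P^1$
with a given $p_g\ge 2$;
\item the space of smooth surfaces of a given degree $\ge 5$ in $\P^3$.
\end{enumerate}
\end{corollary}

Both bounds are sharp, as $K3$ surfaces show. Subvarieties of Shimura type
with infinitely many maximal points also exist when $p_g\ge2$; an example
is the family $C_t\times C_t$ with $C_t: y^2=x^6+tx^3+1$
(see~\cite{Beauville}).
\par\medskip
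One input deserves special mention. We use that there is an absolute
constant $\vartheta<1$ such that no Dedekind zeta function vanishes in the
half-plane $\operatorname{Re}s>\vartheta$. This is Theorem~17.1 of the
recent preprint of Liu~\cite{Liu}, which extends~\cite{OpenAI}. We quote it
without independent verification, and it enters only through
Lemma~\ref{lem:Cheb}. A reader who prefers not to rely on it should read
the three statements above, and Theorem~\ref{thm:Galois}, as conditional on
this weak form of the generalized Riemann hypothesis.
\par\medskip
Theorem~\ref{thm:1} is a statement of Andr\'e--Oort type. However, the
period domain is not Hermitian when $p_g\ge 2$, and maximal surfaces are
not expected to have complex multiplication in general
(Totaro~\cite{Totaro}). For general variations of Hodge structure, Baldi,
Klingler and Ullmo~\cite{BKU} controlled the atypical Hodge loci of
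positive period dimension, whereas maximal points have period dimension
zero. For isolated points, Papas~\cite{Papas} and Urbanik~\cite{Urbanik}
obtained height bounds on curves with a suitable degeneration.

We follow the strategy of Pila and Zannier~\cite{PZ}. The main new step is
a lower bound for Galois orbits (Theorem~\ref{thm:Galois}), proved without
heights or class field theory. It rests on the fact that the period of a
maximal point is unramified at all large primes not dividing its
discriminant. The use of small primes in problems of this kind goes back to
Edixhoven~\cite{Edixhoven}. The comparison of complex and $p$-adic period
maps through their common power series is as in Lawrence and
Venkatesh~\cite{LV}. The deduction of Theorem~\ref{thm:2} from
Theorem~\ref{thm:1} adapts an idea of Ullmo~\cite{Ullmo}.

\section{Preliminaries}
\subsection{Transcendental lattice of maximal surfaces}
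We put $n:=p_g$, $h:=h^{1,1}$ and $b:=2n+h$. Let $\Lambda$ be a fiber of
$H$. It is a unimodular lattice of rank $b$ containing the class $\eta$ of
the polarization. Let $\check D$ be the variety of isotropic $n$-planes in
$\eta^\perp\subset\Lambda_\C$. The lifted period map sends $s$ to
$F_s:=H^{2,0}(X_s)\in\check D$. By Griffiths transversality, its
differential takes values in the {\em horizontal\/} subspace
$\Hom(F_s,F_s^\perp/F_s)$.

Let $\theta_s\in\End(\Lambda_\R)$ be the orthogonal projector onto
$F_s\oplus\overline{F_s}$. By the Lefschetz $(1,1)$ theorem, $s$ is maximal
if and only if $\theta_s$ is rational. In that case, let $NS_s\subset H_s$
be the N\'eron--Severi lattice, $T_s$ its orthogonal complement, and
$$
d(s):=|T_s^\vee/T_s|=|NS_s^\vee/NS_s|.
$$
Then $d(s)\,\theta_s$ is integral.

Throughout, $U\subset S$ is the Zariski open set on which the period map is
an immersion.

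\begin{lemma}\label{lem:alg}
The locally defined map $s\mapsto\theta_s$ is a real analytic immersion on
$U$. Every maximal point of $U$ is defined over $\Qb$.
\end{lemma}
\begin{proof}
A tangent vector at $F$ killed by $d\theta$ maps $F$ into
$(F\oplus\overline F)/F$, so it is horizontal only if it is zero. If $s\in
U$ is maximal, then by specialization so is every point of its Zariski
closure over $\Qb$. There $\theta$ is rational, hence locally constant, and
so the closure is a point.
\end{proof}

\subsection{Subvarieties of Shimura type}
Let $Z\subset S_\C$ be irreducible. The group $M_Z$ is semisimple and is
normal in the Mumford--Tate group of a very general point of $Z$
(Deligne, Andr\'e~\cite{Andre}). Its complex Lie algebra has a Hodge
decomposition $\bigoplus_{i=-2}^{2}\m^i$. The domain $D_Z$ is open in a
closed orbit $\check D_Z\subset\check D$ of $M_Z(\C)$, whose tangent space
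is $\m^{-1}\oplus\m^{-2}$, with horizontal part $\m^{-1}$. The image of the
lifted period map of $Z$ is Zariski dense in $\check D_Z$, because its
closure is stable under the monodromy.

The group $M_Z$ and the rank of the period map do not change under
pull-back by a dominant morphism. Since the Gauss--Manin connection has
regular singularities, $M_Z(\C)$ is the identity component of its
differential Galois group. Hence being of Shimura type is preserved by all
automorphisms of $\C$ that fix a field of definition of $\pi$.

The next lemma is the case of curves in the Ax--Schanuel theorem.
\begin{lemma}[Bakker and Tsimerman~\cite{BT} Theorem 1.1]\label{lem:AS}
Let $Z$ be the Zariski closure of a non-constant germ of holomorphic curve
in $S$. If the lifted periods of the germ lie in a closed algebraic subset
$Y\subset\check D_Z$, then $\dim Z+\dim Y\ge\dim D_Z+1$. \qed
\end{lemma}

\begin{lemma}\label{lem:criteria}
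Let $z\mapsto s(z)$ be a non-constant germ of holomorphic curve in $U$,
with Zariski closure $Z$. Then $Z$ is of Shimura type in each of the
following cases.

{\rm (a)} The planes $F_{s(z)}$ lie on an algebraic curve in $\check D$.

{\rm (b)} There is an algebraic curve $\Theta\subset\End(\Lambda_\C)$ of
self-adjoint idempotents of rank $2n$ such that each $F_{s(z)}$ is
contained in the image of a member of $\Theta$.
\end{lemma}
\begin{proof}
The period map of $Z$ has generic rank $\dim Z\le\dim\m^{-1}$. So (a)
follows at once from Lemma~\ref{lem:AS}.

In case (b), let $T$ be the image of a member of $\Theta$, and put
$Y_T:=\{F\in\check D_Z\;;\;F\subset T\}$. As $T$ is non-degenerate of
dimension $2n$, we have $T\cap F^\perp=F$ for $F\in Y_T$. So the Zariski
tangent spaces of $Y_T$ contain no non-zero horizontal vector, and
$\dim Y_T\le\dim D_Z-\dim\m^{-1}$. Applying Lemma~\ref{lem:AS} to the
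closure of the union of the $Y_T$, we get $\dim Z\ge\dim\m^{-1}$. Thus, at
a general point, $\m^{-1}$ is the tangent space of a horizontal
submanifold, and so $[\m^{-1},\m^{-1}]=0$. Then
$\bigoplus_{i\ge-1}\m^i$ is the Lie algebra of a parabolic subgroup. Its
orbit through the period point is closed, and is a leaf of the horizontal
distribution. This leaf contains the lifted period image of $Z$, which is
Zariski dense in $\check D_Z$. Hence $\dim D_Z=\dim\m^{-1}=\dim Z$.
\end{proof}

By Cattani, Deligne and Kaplan~\cite{CDK}, the triples $(s,s',\gamma)$ in
which $\gamma:H_s\to H_{s'}$ is a Hodge isometry preserving $\eta$ form an
algebraic variety, finite over $S\times S$.

\begin{lemma}\label{lem:slice}
Suppose that the period map has generic rank $r>0$. Then there is a smooth
irreducible locally closed $S'\subset S$ of dimension $r$, defined over
$\Qb$, on which the period map is an immersion. Moreover, there is an
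irreducible complex variety $R$, with a dominant morphism $a:R\to S$ and a
flat morphism $a':R\to S'$, such that $a^*H\cong a'^*H$ as polarized
variations of Hodge structure.
\end{lemma}
\begin{proof}
Take $S'$ transversal to the fiber of the period map at a point
$s\in S(\Qb)$ of rank $r$. The variety of triples over $S\times S'$
contains the graph of a local retraction $S\to S'$ at $s$. Let $R$ be a
suitable dense open subset of a component containing this graph.
\end{proof}

\subsection{Power series with factorial denominators}
Let $\kappa$ be a field of characteristic $0$. Let
$\AAA\subset\kappa[[t_1,\dots,t_m]]$ consist of the series $\sum a_jt^j$
for which there are an integer $c\ge1$ and a finitely generated subring
$A\subset\kappa$ with $(c|j|)!\,a_j\in A$ for all multi-indices $j$. These
rings form a Weierstrass system in the sense of Denef and
Lipshitz~\cite{DL}. We need only the following.

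\begin{lemma}\label{lem:series}
The ring $\AAA$ is noetherian and local, with completion $\kappa[[t]]$. In
particular, $I\kappa[[t]]\cap\AAA=I$ for every ideal $I$ of $\AAA$.
\end{lemma}
\begin{proof}
Since $i!\,j!$ divides $(i+j)!$, the set $\AAA$ is a local
$\kappa$-algebra, stable under linear changes of variables. By R\"uckert's
induction on $m$, it suffices to check Weierstrass division in $\AAA$.

Let $f\in\AAA$ be regular of order $r$ in $t_m$. Give $t_m$ the weight $1$
and the other variables the weight $r+1$. After scaling, $f=t_m^r-f_1$,
where all terms of $f_1$ have weight $>r$. Let $\tau(g)$ be the quotient of
$g$ on division by $t_m^r$. The quotient of $g$ on division by $f$ is
$\sum_{i\ge0}(\tau\circ f_1)^i\tau(g)$. If $t^j$ has weight $w$, its
coefficient in this sum is a sum of products of one coefficient of $g$ and
$i\le w$ coefficients of $f_1$. The multi-indices in each product have
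total weight $w+(i+1)r$, which is $O(|j|)$ for $j\ne0$. Hence the quotient,
and so the remainder, lies in $\AAA$ whenever $g$ does.
\end{proof}

\subsection{Small primes with a given Frobenius}
\begin{lemma}\label{lem:Cheb}
There is an absolute constant $c$ with the following property. Let $L/K$ be
a Galois extension of number fields, $g\in\Gal(L/K)$, and $a$ a positive
integer. Then $g$ is a Frobenius element of a prime of $K$ that is
unramified in $L$, is prime to $a$, and has norm at most
$$
(2+\log|\operatorname{disc}L|+[L:\Q]\log a)^c.
$$
\end{lemma}
\begin{proof}
Let $\psi_C(x)$ be the weighted count of prime powers attached to the
conjugacy class $C$ of $g$. The explicit formula of Lagarias and
Odlyzko~\cite[Theorem~7.1]{LO} expresses $\psi_C$ in terms of zeros of
$\zeta_L$. By~\cite[Theorem~17.1]{Liu}, the non-trivial zeros satisfy
$1-\vartheta\le\operatorname{Re}s\le\vartheta$. Truncating at height $x$
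gives
$$
\Bigl|\psi_C(x)-\frac{|C|}{[L:K]}\,x\Bigr|\ll
x^\vartheta\log x\,(\log|\operatorname{disc}L|+[L:\Q]\log x).
$$
Proper prime powers and divisors of $a$ contribute
$O([L:\Q](x^{1/2}\log x+\log a))$. Since
$[L:\Q]\ll1+\log|\operatorname{disc}L|$, the main term dominates when $x$
has the stated size.
\end{proof}

\subsection{Models of the family}\label{subsec:models}
We say that $\pi$ is {\em prepared\/} over a number field $k$ if it is
defined over $k$ and the following hold.
\begin{enumerate}
\item[$(P1)$] The open set $U$ is not empty.
\item[$(P2)$] Put $H_\ell:=R^2\pi_*\Z_\ell(1)/\text{torsion}$. Then
$H_3/3H_3$ is a constant sheaf on the $k$-variety $S$.
\item[$(P3)$] There is a smooth compactification $\bar S$ whose boundary is
a simple normal crossing divisor with geometrically irreducible strata. The
family extends to a proper, log smooth and saturated morphism
$\bar\XXX\to\bar S$, with log structures given by the boundary and its
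preimage.
\end{enumerate}
A family satisfying $(P1)$ becomes prepared after a dominant generically
finite base change. This follows from semistable
reduction~\cite[Theorem~2.7]{ALT} and Kawamata's covering trick as
in~\cite{AK}.

Let $\pi$ be prepared. The second relative log de Rham cohomology $\HHH$ is
the canonical extension to $\bar S$ of the Gauss--Manin
bundle~\cite{IKN}. It has a perfect flat pairing, nilpotent residues $N_j$
along the boundary components, and Hodge subbundles
$\FFF^2\subset\FFF^1=(\FFF^2)^\perp$. Let $S^+\subset\bar S$ be the
complement of the components with $N_j\ne0$. The variation $H$ extends to
$S^+$.

We spread out all these data over $\OOO_k[1/N]$, in such a way that $\HHH$
and $\FFF^i$ commute with base change. We write
$\SSS\subset\SSS^+\subset\bar\SSS$ for the smooth models. The integer $N$
is divisible by $\operatorname{disc}k$, and will be enlarged finitely many
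times. By purity of the branch locus, $H_\ell$ extends to a lisse sheaf on
$\SSS^+[1/\ell]$ for every $\ell$.

\begin{lemma}\label{lem:residue}
Let $B$ be a locally closed boundary stratum outside $S^+$, lying on
components with residues $N_1,\dots,N_r$. Let $\Pi$ be the abelian group
generated by the $N_j|_B$. Then $\sum\nu_jN_j|_B\ne0$ for all positive
integers $\nu_j$. After enlarging $N$, the map
$$
\Pi\otimes\OOO_B\longrightarrow\Hom(\gr_\FFF^1,\gr_\FFF^0)|_B
$$
is injective at every point of the integral model of $B$.
\end{lemma}
\begin{proof}
All elements of the open monodromy cone have the same weight filtration,
and each $N_j$ has type $(-1,-1)$ for the limit mixed Hodge
structure~\cite{CK}. This gives the first assertion. Up to a common scalar,
the $N_j$ are rational, so $\Pi\otimes\C$ embeds into $\End(\HHH_x)$ for
each $x\in B(\C)$. A non-zero element has type $(-1,-1)$, and so it induces
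a non-zero map $\gr^2\to\gr^1$ or $\gr^1\to\gr^0$. These two maps are
adjoint up to sign, so both are non-zero. Injectivity in characteristic $0$
now spreads out.
\end{proof}

\subsection{The relation of equal periods}\label{subsec:relation}
We keep $\pi$ prepared. Consider the triples $(s,s',\gamma)$ over
$S^+\times S^+$ in which the Hodge isometry $\gamma$ preserves both $\eta$
and the trivialization modulo $3$. By Minkowski's lemma,
$\gamma=\gamma_{s,s'}$ is determined by $(s,s')$. By~\cite{CDK}, these
triples therefore form a closed algebraic equivalence relation
$\KKK\subset S^+_\C\times S^+_\C$. Its classes in $U$ are finite, of
cardinality bounded by a constant $m_0$.

Let $\KKK_0$ be the union of the irreducible components of $\KKK$ that meet
the diagonal. Near a point of the diagonal, $\KKK$ consists of the pairs
for which parallel transport carries $F_s$ to $F_{s'}$. This condition is
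expressed by the formal solutions of the Gauss--Manin connection. Hence
$\KKK_0$ is stable under $\operatorname{Aut}(\C/k)$, and is defined over
$k$.

Over $\Qb$, the isometry $\gamma$ identifies the two pull-backs of $H_\ell$
to $\KKK_0$. Since $\KKK_0$ is connected, it is the only isomorphism that
is the identity on the diagonal. Therefore $\gamma$ is defined over $k$.

\begin{lemma}\label{lem:specialization}
After enlarging $N$, the following holds for all primes $p\nmid N$ and
$\ell\ne p$. Suppose that $(s,s')\in\KKK_0(\overline{\Q}_p)$, and that $s$
and $s'$ reduce to the same point $\bar s\in\SSS^+(\overline\F_p)$. Then
$\gamma_{s,s'}$ is the composite of the specialization isomorphisms
$H_{\ell,s}\cong H_{\ell,\bar s}\cong H_{\ell,s'}$.
\end{lemma}
\begin{proof}
Take the normalization of the closure of $\KKK_0$ in
$\SSS^+\times\SSS^+$. Enlarge $N$ so that the preimage $\Delta$ of the
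diagonal in it is flat over $\Z$. By normality, $\gamma$ extends over this
scheme with $\ell$ inverted. It is the identity on the generic fiber of
$\Delta$, hence on $\Delta[1/\ell]$. A lift of $(s,s')$ specializes to a
point of $\Delta$.
\end{proof}

\section{Bounding the discriminant}
In this section $\pi$ is prepared over $k$. The letter $c$ denotes positive
constants that depend only on $\pi$ and its models, and may change from
line to line.

\begin{theorem}\label{thm:Galois}
Every maximal point $s$ of $U$ satisfies $d(s)\le c\,[k(s):\Q]^c$.
\end{theorem}

We begin with a local statement. For a prime $p\nmid N$, put
$W:=W(\overline\F_p)$ and $E_0:=W[1/p]$, and fix an embedding
$k\subset E_0$. Let $E/E_0$ be an extension of degree $e<p$, which is
necessarily cyclic. Let $\varpi$ be a uniformizer of $E$. For $s\in S(E)$,
we put $V:=H^2(X_{s,\bar E},\Q_p)$, and let
$\bar s\in\bar\SSS(\overline\F_p)$ be the reduction of $s$. We regard $s$
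also as an $\OOO_E$-point of $\bar\SSS$, so that $\HHH_s$ is a lattice in
$H^2_{\mathrm{dR}}(X_s/E)$.

\begin{proposition}\label{prop:local}
There is a constant $C$ such that the following hold whenever $p>Ce$, the
geometric fiber at $s\in S(E)$ is maximal, and $p\nmid d(s)$.
\begin{enumerate}
\item The point $\bar s$ lies in $\SSS^+$.
\item We have $(s,\sigma s)\in\KKK_0$ for all $\sigma\in\Gal(E/E_0)$.
\item Every subrepresentation of $V$ is the restriction of a crystalline
representation of $\Gal(\bar E/E_0)$.
\end{enumerate}
\end{proposition}

We take $C>\max(N,b+1)$ from the start, and give two lemmas before the
proof. Using \'etale coordinates at $\bar s$, choose a morphism
$g:\Spec W[[u]]\to\bar\SSS$ with $g(\varpi)=s$. We can arrange that the
equations of the boundary components through $\bar s$ pull back to
$u^{\nu_j}$ times units, with $\nu_j>0$. Then $g^*\HHH$ has a log
connection with residue $N_\nu:=\sum\nu_jN_j$.

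Let $v(u)=\sum v_iu^i$ be a horizontal section over $E_0[[u]]$, written in
a basis of $g^*\HHH$. It is determined by $v_0$, which is an arbitrary
element of $\ker N_\nu$. The recursion for $v_i$ inverts $i+N_\nu$, so
$|v_i|\le|i!|^{-b}|v_0|$. As $p-1>be$, the series converges at $\varpi$,
and
\begin{equation}\label{eq:close}
|v(\varpi)-v_0|<|v_0|\qquad(v_0\ne0).
\end{equation}

\begin{lemma}\label{lem:HK}
The subspace $\Dcris(V)\subset H^2_{\mathrm{dR}}(X_s/E)$ consists of the
values $v(\varpi)$ of these horizontal sections.
\end{lemma}
\begin{proof}
This restates the semistable comparison theorem (Tsuji~\cite{Tsuji}; for
log smooth models with reduction of Cartier type, see Colmez and
Nizio\l~\cite{CN}). That theorem identifies $\Dcris(V)$ with the kernel of
the monodromy operator on the Hyodo--Kato cohomology of the special fiber
of $\bar\XXX_s$. Now $g^*\bar\XXX$ is a log smooth lifting of $\bar\XXX_s$.
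So $g^*\HHH$ computes log crystalline cohomology, with its connection, over
the divided power envelope of $W[[u]]\to\OOO_E$. The Hyodo--Kato cohomology
is the fiber at $u=0$, and its monodromy operator is the residue. By
construction, the Hyodo--Kato isomorphism lifts a class by a section
compatible with the connection, and then puts $u=\varpi$
(\cite[\S5]{HK}, \cite[\S4.4]{Tsuji}).
\end{proof}

\begin{lemma}\label{lem:Chern}
Under the hypotheses of Proposition~{\rm\ref{prop:local}}, let
$\lambda_1,\dots,\lambda_h$ be the de Rham Chern classes of a basis of
$NS_s$. They lie in $\Dcris(V)\cap\FFF^1_s$, and their reductions form a
basis of $\gr^1_\FFF\HHH_{\bar s}$.
\end{lemma}
\begin{proof}
The Galois action on $NS_s$ has finite image, and is trivial modulo $3$ by
$(P2)$. So it is trivial, and $\lambda_i\in\Dcris(V)$.

Integrality can be checked after extending $E$, so we may assume that the
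line bundles are defined over $E$. The scheme $\bar\XXX_s$ is log regular.
It has a log blow-up $f:\XXX'\to\bar\XXX_s$ with $\XXX'$ regular and
$Rf_*\OOO=\OOO$ (Kato~\cite[(10.4), (11.3)]{Kato},
Nizio\l~\cite{Niziol}). The line bundles extend to $\XXX'$. Since $f$ is
log \'etale, the two models have the same filtered log de Rham cohomology.
Hence $\lambda_i\in\FFF^1_s$. The Gram determinant of the $\lambda_i$ is
the unit $\pm d(s)$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{prop:local}}]
(1) Suppose that $\bar s$ lies on a stratum outside $\SSS^+$. By
Lemma~\ref{lem:residue}, $N_\nu$ is a non-zero multiple of a primitive
element $N'\in\Pi$. Write $\lambda_i=v_i(\varpi)$ with $v_i(u)$ horizontal.
By \eqref{eq:close}, $v_i(0)$ is integral and has the same reduction as
$\lambda_i$. It is killed by $N_\nu$, and so by $N'$. By
Lemma~\ref{lem:Chern}, $N'$ induces the zero map $\gr^1\to\gr^0$ at
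$\bar s$. This contradicts Lemma~\ref{lem:residue}.
\par\medskip
We now prove (2) and (3). Cover $\SSS^+$ by finitely many affine open sets,
each with \'etale coordinates and a decomposition
$\HHH=\FFF^2\oplus\GGG^1\oplus\GGG^0$ into free modules, where
$\FFF^1=\FFF^2\oplus\GGG^1$. Let $x$ be a point of a chart, and let $t$ be
the coordinates centered at $x$. In the formal flat trivialization at $x$,
the bundle $\FFF^2$ is the graph of
$$
(\alpha(t),\beta(t)):\FFF^2_x\longrightarrow\GGG^1_x\oplus\GGG^0_x,
\qquad\alpha(0)=0,\quad\beta(0)=0.
$$
Multiplied by $|j|!$, the coefficients of $t^j$ in the trivialization, in
$\alpha$ and in $\beta$ are regular functions of $x$ on the integral chart.
We put
$$
\Delta\alpha:=\alpha(t)-\alpha(t'),\qquad
\Delta\beta:=\beta(t)-\beta(t').
$$
The absolute value of a matrix will mean the maximum over its entries.

\begin{claim}\label{claim:arith}
Let $x$ be any $W$-point lifting $\bar s$. At $t=t(s)$ and
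$t'=t(\sigma s)$, we have $|\Delta\alpha|\le|\Delta\beta|$.
\end{claim}
Parallel transport $\HHH_x\otimes\OOO_E\to\HHH_s$ converges, and is the
identity modulo $\varpi$. Pulling it back by $g$ and using
Lemma~\ref{lem:HK}, we see that it identifies $\HHH_x[1/p]$ with
$\Dcris(V)$. In particular, $V$ is crystalline. By Lemma~\ref{lem:Chern},
the $\lambda_i$ correspond to elements $w_i$ of the $W$-module $\HHH_x$.
For $f\in\FFF^2_x$ we have
$$
\langle f+\alpha(t)f+\beta(t)f,\;w_i\rangle=0,
$$
because $\FFF^2_s$ is orthogonal to $\lambda_i$. The coefficients of this
equation are fixed by $\sigma$. Subtracting its conjugate gives
$\langle\Delta\alpha\,f,w_i\rangle=-\langle\Delta\beta\,f,w_i\rangle$. By
Lemma~\ref{lem:Chern}, the pairing between $\GGG^1_x$ and the span of the
$w_i$ is perfect over $W$. The claim follows.

\begin{claim}\label{claim:geom}
Let $x$ be a point with values in a field $\kappa$ of characteristic $0$.
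Let $J\subset\kappa[[t,t']]$ be the ideal generated by the entries of
$\Delta\alpha$ and $\Delta\beta$, and let $\mathfrak n$ be the maximal
ideal. Then the entries of $\Delta\beta$ are integral over $\mathfrak nJ$.
\end{claim}
The plane $\FFF^1=(\FFF^2)^\perp$ is determined by $\alpha$ and $\beta$. So
Griffiths transversality reads $d\beta=\mu\,d\alpha$, where $\mu$ is a
matrix of power series without constant term in the entries of $\alpha$ and
$\beta$. Hence
$$
d(\Delta\beta)=\mu(t)\,d(\Delta\alpha)+(\mu(t)-\mu(t'))\,d\alpha(t'),
$$
and $\mu(t)-\mu(t')$ has entries in $J$. Restrict this to a formal arc
through the origin, with parameter $z$ and with coefficients in any
extension of $\kappa$. Contracting with $z\,\partial/\partial z$ gives
$\ord\Delta\beta\ge\ord\mathfrak n+\ord J$. The claim follows from the
valuative criterion for integral dependence.

\begin{claim}\label{claim:transfer}
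If $C$ is large enough, then $(s,\sigma s)\in\KKK_0$, and $\sigma$
preserves the subspace $\FFF^2_s[1/p]$ of $\Dcris(V)\otimes_{E_0}E$.
\end{claim}
Otherwise there are counterexamples $(p_i,E_i,s_i,\sigma_i)$ with
$p_i/e_i\to\infty$, all reducing into one chart. Fix a non-principal
ultrafilter; ``almost all $i$'' refers to it. Let $W^*\subset\OOO^*$ be the
ultraproducts of the rings $W_i\subset\OOO_{E_i}$. They are henselian
valuation rings with the same residue field $\kappa$. This field is
algebraically closed of characteristic $0$, and has the cardinality of
$\C$. So $\kappa\cong\C$ over $k$.

Choose a coefficient field $\kappa\subset W^*$ containing $k$. The
reductions $\bar s_i$ define a $\kappa$-point $x$ of the chart. As a
$W^*$-point, $x$ is represented by $W_i$-points $x_i$ lifting $\bar s_i$.
Let $t_i$ and $t_i'$ be the coordinates of $s_i$ and $\sigma_is_i$ centered
at $x_i$.

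Let $\AAA\subset\kappa[[t,t']]$ be the ring of Lemma~\ref{lem:series}. Let
$f\in\AAA$, with constant $c$ and ring of coefficients $A$. Since $A$ is
finitely presented, the inclusion $A\subset W^*$ is represented by
homomorphisms $A\to W_i$, and any two choices agree for almost all $i$.
They turn $f$ into series $f_i$ over $W_i[1/p_i]$. For almost all $i$ we
have $ce_i<p_i-1$. Then $f_i$ converges at $(t_i,t_i')$ to an integral
element congruent to its constant term. We obtain a local homomorphism
$$
\mathrm{ev}:\AAA\longrightarrow\OOO^*.
$$

The ring $\AAA$ contains the entries of $\Delta\alpha$ and $\Delta\beta$,
and the Taylor series of regular functions. On these, $\mathrm{ev}$ is
evaluation at $(s_i,\sigma_is_i)$. An element $y$ is integral over an ideal
$I$ if and only if $y^r\in I(I,y)^{r-1}$ for some $r$. So, by
Lemma~\ref{lem:series}, Claim~\ref{claim:geom} holds in $\AAA$. Applying
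$\mathrm{ev}$, we find
$$
|\Delta\beta|\le\max(|t|,|t'|)\cdot\max(|\Delta\alpha|,|\Delta\beta|)
\quad\text{in }\OOO^*.
$$
Together with Claim~\ref{claim:arith}, this forces
$\mathrm{ev}(\Delta\alpha)=\mathrm{ev}(\Delta\beta)=0$. Thus $\sigma_i$
preserves $\FFF^2_{s_i}[1/p_i]$ for almost all $i$.

Finally, identify $\kappa$ with $\C$. The zero set of $J$ is the analytic
germ of $\KKK_0$ at $(x,x)$. By the analytic Nullstellensatz, each equation
$f$ of $\KKK_0$ has a power in $J$. By Lemma~\ref{lem:series}, this
membership holds in $\AAA$, so $\mathrm{ev}(f)=0$. Hence
$(s_i,\sigma_is_i)\in\KKK_0$ for almost all $i$. This contradiction proves
the claim.
\par\medskip
Claim~\ref{claim:transfer} contains (2). It also shows that the Hodge
filtration on $\Dcris(V)\otimes E$ is defined over $E_0$. The same is then
true for any subrepresentation of $V$. The resulting filtered
$\varphi$-module over $E_0$ is weakly admissible, and so comes from a
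crystalline representation~\cite{CF}. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:Galois}}]
We put
$$
K:=k(s),\qquad\delta:=[K:\Q],\qquad d:=d(s),\qquad B:=2+\delta+\log d.
$$
We may assume $C\ge m_0+4$. Call a prime $p$ {\em good\/} if $p>C\delta$
and $p\nmid d$. Proposition~\ref{prop:local} applies to $s$ at every place
of $\Qb$ over a good prime. Let $\ell$ be the least good prime. By
Chebyshev's estimate, $\ell\le B^c$.

\begin{step}
We descend $H_{\ell,s}$ to a field with small discriminant. On the orbit of
$s$ under $\Gal(\Qb/k)$, consider the equivalence relation generated by
$\KKK_0$. It is Galois invariant and is contained in $\KKK$. Let
$K_0\subset K$ be the fixed field of the stabilizer of the class of $s$.
Then $[K:K_0]\le m_0$.

For equivalent points $s'$ and $s''$, the isometry $\gamma_{s',s''}$ is a
composite of isometries attached to points of $\KKK_0$. These are Galois
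equivariant by Subsection~\ref{subsec:relation}. So the formula
$$
\varrho(\sigma):=\gamma_{\sigma s,s}\circ\sigma
$$
defines a representation of $\Gal(\Qb/K_0)$ on $H_{\ell,s}$, which extends
the natural action of $\Gal(\Qb/K)$. Let $L/K_0$ be the extension cut out
by $\varrho$ modulo $\ell$. We have $[L:\Q]\le\delta\ell^{b^2}\le B^c$.

Let $\sigma$ lie in an inertia group at a good prime $p\ne\ell$. By
Proposition~\ref{prop:local}~(2), $\sigma$ fixes $K_0$. By
Proposition~\ref{prop:local}~(1), $H_\ell$ is lisse at $\bar s$, so
$\sigma:H_{\ell,s}\to H_{\ell,\sigma s}$ is the identification through
$H_{\ell,\bar s}$. Lemma~\ref{lem:specialization} now gives
$\varrho(\sigma)=1$. Thus $L/\Q$ is ramified only at $\ell$ and at primes
that are not good. By Hensel's bound for the different, each such prime $p$
contributes at most $[L:\Q](\log p+\log[L:\Q])$ to
$\log|\operatorname{disc}L|$. Therefore
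\begin{equation}\label{eq:disc}
\log|\operatorname{disc}L|\le B^c.
\end{equation}
\end{step}

\begin{step}
Let $\tau\in\Gal(\Qb/K)$ be an element of an inertia group at $\ell$ that
lifts a generator of tame inertia. We show that, for $1\le f\le m_0$, the
eigenvalue $1$ of $\tau^f$ on $H_{\ell,s}/\ell$ has algebraic multiplicity
exactly $h$.

Since $\ell\nmid d$, we have
$H_{\ell,s}=(NS_s\otimes\Z_\ell)\oplus T_\ell$, where $T_\ell$ is the
orthogonal complement. The action on the first summand is trivial. As $s$
is maximal, $T_\ell$ has only the Hodge--Tate weights $1$ and $-1$. By
Proposition~\ref{prop:local}~(3) with $p=\ell$, the action of inertia on
$T_\ell\otimes\Q_\ell$ extends to a crystalline representation of
$\Gal(\bar E/E_0)$. Here $e=[E:E_0]\le\delta$.

We apply the theorem of Fontaine and Laffaille~\cite[Th\'eor\`emes~5.3
and~8.4]{FL} to a Tate twist of this representation. It shows that its
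semisimplified reduction is, over $\overline\F_\ell$, a sum of characters
$\omega_r^{a}$. Here $\omega_r$ is a fundamental character of level $r$,
and $a=\sum_{i<r}a_i\ell^i$ with all $a_i=\pm1$. So
$0<|a|\le(\ell^r-1)/(\ell-1)$. Now $\omega_r(\tau)$ is the $e$-th power of
a generator of $\F_{\ell^r}^\times$, and $ef<\ell-1$. Hence $\ell^r-1$ does
not divide $efa$, and $\omega_r^a(\tau^f)\ne1$.
\end{step}

\begin{step}
By Lemma~\ref{lem:Cheb} and \eqref{eq:disc}, the image of $\tau$ in
$\Gal(L/K_0)$ is a Frobenius element of a prime of $K_0$ that is unramified
in $L$, is prime to $\ell d$, and has norm at most $B^c$. Choose a prime of
$K$ above it. Its relative residue degree is some $f\le m_0$, so its norm
$q$ is at most $B^c$. Let $\phi\in\Gal(\Qb/K)$ be a geometric Frobenius
element at this prime. Modulo $\ell$, it acts as a conjugate of
$\tau^{-f}$.

The surface $X_s$ may have bad reduction at this prime. Nevertheless, by
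Ochiai~\cite{Ochiai} and Saito~\cite{Saito}, the polynomial
$$
P(x):=\det(x-\phi\mid H^2(X_{s,\Qb},\Q_{\ell'}))
$$
has integer coefficients and is independent of $\ell'\nmid q$, and its
roots have absolute value at most $q^2$. We write $P(x)=(x-q)^hP_T(x)$. By
Step~2,
$$
0<|P_T(q)|\le(2q^2)^{2n}.
$$
\end{step}

\begin{step}
Let $\ell'$ be a prime dividing $d$, and let $T_{\ell'}$ be the orthogonal
complement of $NS_s$ in $H_{\ell',s}$. The element $\phi$ acts trivially on
$NS_s$. By unimodularity it acts trivially on
$T_{\ell'}^\vee/T_{\ell'}$; that is,
$(1-\phi)T_{\ell'}^\vee\subset T_{\ell'}$. Hence the $\ell'$-part of $d$
divides $\det(1-\phi\mid T_{\ell'})=q^{-2n}P_T(q)$. It follows that $d$
divides $P_T(q)$, and so
$$
d\le(2+\delta+\log d)^c.
$$
\end{step}
This inequality implies the theorem.
\end{proof}

\section{Distribution of maximal surfaces}
Let $\pi$ be prepared. We cover $\bar S(\C)$ by finitely many small
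polydiscs, each relatively compact in a coordinate polydisc adapted to the
boundary. In each of them, we write the coordinates defining components
with $N_j\ne0$ as $\exp(2\pi iz_j)$, where
$0\le\operatorname{Re}z_j\le1$ and $y_j:=\operatorname{Im}z_j\ge1$. We then
fix a flat marking of $H$ by $\Lambda$. Let $\Omega$ be the disjoint union
of the resulting regions, restricted to the preimage of $U$.

The map $\theta:\Omega\to\End(\Lambda_\R)$ is definable in
$\R_{\mathrm{an,exp}}$, by the nilpotent orbit theorem~\cite{Schmid} (see
also~\cite{BKT}). Its fibers are discrete by Lemma~\ref{lem:alg}. By
o-minimality, they are finite of bounded cardinality.

\begin{lemma}\label{lem:height}
If $z\in\Omega$ lies over a maximal point $s$, then the rational matrix
$\theta(z)$ has height at most $c\,d(s)^c$.
\end{lemma}
\begin{proof}
We regard $\theta$ as a point of the symmetric space of positive
$2n$-planes in $\eta^\perp\subset\Lambda_\R$. By the Schwarz lemma for
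horizontal maps~\cite{Schmid}, $\theta$ is Lipschitz for the Poincar\'e
metrics in the coordinates above.

Let $\theta'$ be the value of $\theta$ after replacing $z_j$ by $z_j+1$. It
is the conjugate of $\theta$ by an integral isometry of infinite order.
Stabilizers of points in the integral group are finite, so
$\theta'\ne\theta$. Hence $\operatorname{tr}(\theta\theta')-2n$ is a
positive rational number with denominator dividing $d(s)^2$. It equals
$\sum\sinh^2r_i$, where the $r_i$ are the hyperbolic principal angles
between the two planes, and so it is $O(y_j^{-2})$. Thus
$y_j\le c\,d(s)$ for all $j$.

Consequently $\theta(z)$ is at distance $O(1+\log d(s))$ from a base point,
and its entries are at most $c\,d(s)^c$ in absolute value. Their
denominators divide $d(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:1}}]
The essential case is the following.

\begin{claim}\label{claim:prepared}
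If $\pi$ is prepared, then all but finitely many maximal points of $U$ lie
on subvarieties of Shimura type.
\end{claim}

Assume the claim for the moment. By induction on $\dim S$, it is enough to
prove the theorem for the points of some dense open subset of $S_\C$.
Indeed, we may take this subset to be defined over $\Qb$, because
maximality and lying on a subvariety of Shimura type are stable under
$\operatorname{Aut}(\C/\Qb)$, and conjugate maximal points have the same
period.\footnote{The Zariski closure over $\Qb$ of a maximal point is
irreducible, and $\theta$ is locally constant on it. So the period map is
constant on it, by the proof of Lemma~\ref{lem:alg}.} We may assume that
the period map is not constant.

If $U\ne\emptyset$, we pass to a prepared family by a generically finite
base change, and apply the claim. The closure of the image of a subvariety
of Shimura type is again of Shimura type. In general, we take $S'$ and $R$
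as in Lemma~\ref{lem:slice}; the theorem holds for $S'$ by the case just
treated. Let $x\in R$, so that $a(x)$ and $a'(x)$ have the same period.
Suppose that $a'(x)$ lies on a subvariety $Z'$ of Shimura type. By
flatness, a component of $a'^{-1}(Z')$ through $x$ dominates $Z'$. The
closure of its image in $S$ is of Shimura type and contains $a(x)$. Since
$a(R)$ contains a dense open set, the theorem follows.
\par\medskip
We turn to the proof of Claim~\ref{claim:prepared}. By
Lemma~\ref{lem:height}, only finitely many maximal points of $U$ have
$d(s)$ below a given bound. Let $s$ be a maximal point with $d:=d(s)$
large. Its conjugates over $k$ are maximal points of $U$ with the same $d$.
By Theorem~\ref{thm:Galois} and Lemma~\ref{lem:height}, they give at least
$c^{-1}d^{1/c}$ rational points of $\theta(\Omega)$, of height at most
$c\,d^c$.

Partition $\Omega$ into finitely many definable sets $\Omega_i$, on each of
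which $\theta$ is a homeomorphism onto its image. By the theorem of Pila
and Wilkie~\cite{PW}, for any $\varepsilon>0$, all but $O(X^\varepsilon)$
of the rational points of height at most $X$ in $\theta(\Omega_i)$ lie on
connected infinite semi-algebraic subsets of $\theta(\Omega_i)$. So, for
large $d$, this happens for a point $\theta(z)$ with $z$ over a conjugate
$s'$ of $s$.

By curve selection, there is a non-constant real analytic algebraic germ
$w\mapsto\theta_w$ with $\theta_0=\theta(z)$ and
$\theta_w\in\theta(\Omega_i)$ for small $w\ge0$. Since $\theta$ is an
analytic immersion, we have $\theta_w=\theta_{s(w)}$ for a real analytic
germ $s(w)$ in $U$ with $s(0)=s'$. Extend the germs $s(w)$ and $\theta_w$
holomorphically to complex $w$. By analytic continuation, $\theta_w$ moves
on an algebraic curve of self-adjoint idempotents of rank $2n$, and acts as
the identity on $F_{s(w)}$. By Lemma~\ref{lem:criteria}~(b), $s'$ lies on a
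subvariety of Shimura type. Hence so does its conjugate $s$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:2}}]
(1) The correspondence $R$ of Lemma~\ref{lem:slice} transfers density of
maximal points from $S$ to $S'$. It identifies $M_S$ with $M_{S'}$, and it
carries subvarieties of Shimura type back to $S$ as above. So we may assume
$S=U$. Each period is then taken at only finitely many points. By
Theorem~\ref{thm:1}, the union of the subvarieties of Shimura type is
Zariski dense.

Consider the pairs $(s,\xi)$, where $\xi$ is a nilpotent endomorphism of
$H^2_{\mathrm{dR}}(X_s)$ with $\xi F_s\not\subset F_s$, such that the germ
of the curve $z\mapsto\exp(z\xi)F_s$ lies in the image of the local period
map at $s$. This image is a smooth germ, whose jets depend algebraically on
$s$ through the Gauss--Manin connection. Containment to each finite order
is therefore a Zariski closed condition. So the pairs form an algebraic
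variety, and its image $\Sigma\subset S$ is constructible.

A general point of a subvariety of Shimura type lies in $\Sigma$: take any
non-zero $\xi\in\m^{-1}$. Hence $\Sigma$ is dense, and so contains a dense
open set. Let $s\in\Sigma$ be Hodge generic. Since $\exp(z\xi)F_s$ is an
algebraic curve, Lemma~\ref{lem:criteria}~(a) gives a subvariety $Z\ni s$
of Shimura type. A very general point of $Z$ is also Hodge generic in $S$.
Its Mumford--Tate group contains $M_S$ and normalizes $M_Z$. So $M_Z$ is
normal in $M_S$.

(2) Suppose that the maximal points are dense, and take $Z$ as in (1). If
$M_S$ is almost $\Q$-simple, then $M_Z=M_S$, because $M_Z$ is not trivial.
So $D_Z=D_S$, and $S$ is of Shimura type. If the period map has rank $1$,
then $S'$ is a curve, and the subvariety found above is $S'$ itself. Again
$S$ is of Shimura type.

Conversely, let $S$ be of Shimura type, and let $s$ be a maximal point. By
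real approximation, the translates of $F_s$ by $M_S(\Q)\cap M_S(\R)^+$ are
dense in $D_S$. They all have rational $\theta$. The period map to $D_S$ is
a submersion on a dense open set, so the maximal points are dense.
\end{proof}

\begin{proof}[Proof of Corollary~{\rm\ref{cor:1}}]
In (1), we may restrict to the open set where the Weierstrass surface is
smooth. The monodromy group has finite index in the orthogonal group of the
orthogonal complement of a section and a fiber in case (1)~\cite{dJF}, and
of the hyperplane class in case (2)~\cite{BeauvilleMon}. So
$M_S(\R)^+=SO(2n,m)^+$, with $n=p_g\ge2$ and $m\ge3$, and $M_S$ is almost
simple. Since $\dim\m^{-2}=n(n-1)/2>0$, the domain $D_S$ is not horizontal.
Hence $S$ is not of Shimura type, and Theorem~\ref{thm:2}~(2) applies.
\end{proof}

\begin{remark}
The elliptic surfaces over $\P^1$ with a section and a given $p_g>0$ form
finitely many smooth projective families over $\Qb$, with arbitrary
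singular fibers allowed. By Theorem~\ref{thm:1}, the maximal ones outside
the subfamilies of Shimura type have a finite list of transcendental
lattices, whatever their Mordell--Weil ranks are. Our proof does not make
this list effective. Nor have we shown that finitely many subvarieties of
Shimura type account for the remaining maximal points.
\end{remark}

\end{document}
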